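\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=28mm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Pb}{\mathbb P}
\newcommand{\Lc}{\mathcal L}
\newcommand{\Gc}{\mathcal G}
\newcommand{\Sc}{\mathcal S}
\newcommand{\Rc}{\mathcal R}
\newcommand{\Mc}{\mathcal M}
\newcommand{\Ic}{\mathcal I}
\newcommand{\W}{\mathsf W}
\newcommand{\eb}{\mathbf e}
\newcommand{\eps}{\varepsilon}
\newcommand{\TV}{\mathrm{TV}}
\newcommand{\tmix}{t^N_{\mathrm{mix}}}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\erf}{erf}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}

\begin{document}

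\title[Glauber-Exclusion dynamics: cutoff profile]
{Glauber-Exclusion dynamics: cutoff profile in the whole rapid mixing regime}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Glauber-Exclusion process, mixing time, cutoff profile, reaction-diffusion equation}

\begin{abstract}
We consider the Glauber-Exclusion process on the $d$-dimensional discrete torus of side $N$, for any $d\ge1$ and any positive finite-range jump rate, attractive or not.
If the reaction function has a unique zero and its slope there is $-\kappa<0$, we prove total-variation cutoff at time $\frac{d}{2\kappa}\log N$, with a bounded window and an explicit Gaussian profile.
For every other reaction function the mixing time is at least a power of $N$.
\end{abstract}

\maketitle

\section{Introduction}

A Glauber-Exclusion process is a spin system in which spins flip at rates of order one and are stirred by a symmetric simple exclusion process (SSEP) on the diffusive time scale.
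De Masi, Ferrari and Lebowitz \cite{DMFL} introduced it as a microscopic model of a reaction-diffusion equation.
As a rule it is not reversible and its stationary distribution has no known closed form, so one would like to read its mixing time from the equation.
Tanaka and Tsunoda \cite{TT} and Tran \cite{Tr} obtained results of this kind for attractive flips.
In this article we drop attractiveness, identify the models which mix in time $O(\log N)$, and compute their mixing time up to an additive $o(1)$ in every dimension.

Fix $d\ge1$, and let $\Z_N^d:=(\Z/N\Z)^d$, $n:=N^d$ and $\Omega_N:=\{-1,1\}^{\Z_N^d}$.
A \emph{local function} $\phi$ is a function of the spins in a finite subset of $\Z^d$, both being independent of $N$.
We write $\phi(x,\eta):=\phi(\eta_{\cdot+x})$ for its translates, and $\bar\phi(\rho):=\nu_\rho(\phi)$, where $\nu_\rho$ is the product measure whose spins have mean $\rho\in[-1,1]$.
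The \emph{jump rate} is a strictly positive local function $c$.
We denote its range by $K$, its minimum by $c_0$ and its maximum by $c_1$.
The Glauber-Exclusion process $\{\eta_t\}_{t\ge0}$ has the generator $L_N:=L_G+N^2L_E$, where
\[
L_Gf(\eta):=\sum_{x}c(x,\eta)\big(f(\eta^x)-f(\eta)\big),\qquad
L_Ef(\eta):=\frac12\sum_{e}\big(f(\eta^e)-f(\eta)\big).
\]
Here $\eta^x$ is $\eta$ with the spin at $x$ flipped, $e$ runs over the nearest-neighbor edges, and $\eta^e$ is $\eta$ with the spins at the ends of $e$ exchanged.
Let $P_t:=e^{tL_N}$, let $\pi_N$ be the unique stationary distribution, and put
\[
d_N(t):=\max_{\eta\in\Omega_N}\|P_t(\eta,\cdot)-\pi_N\|_{\TV},\qquad
\tmix(\delta):=\inf\{t\ge0: d_N(t)\le\delta\}.
\]

The \emph{reaction function} is the polynomial $R:=\bar b$, where $b(x,\eta):=-2\eta(x)c(x,\eta)$.
It satisfies $R(1)<0<R(-1)$.
Our hypothesis is
\begin{equation}\label{H}
\text{$R$ has a unique zero $\rho_*$ in $[-1,1]$, and $\kappa:=-R'(\rho_*)>0$.}\tag{H}
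\end{equation}
Let $\varphi_t$ be the flow of $\dot\rho=R(\rho)$ on $[-1,1]$. Under \eqref{H} we define
\begin{equation}\label{Eq:A}
A(\rho):=\lim_{t\to\infty}e^{\kappa t}(\varphi_t(\rho)-\rho_*)
=(\rho-\rho_*)\exp\Big(-\int_{\rho_*}^{\rho}\Big(\frac{\kappa}{R(v)}+\frac1{v-\rho_*}\Big)dv\Big)
\end{equation}
(see Lemma \ref{Lem:PDE}), as well as $A_*:=\max\{A(1),-A(-1)\}$ and $\sigma^2:=2\bar c(\rho_*)/\kappa$.
Recall that $\erf(x)=\frac2{\sqrt\pi}\int_0^xe^{-v^2}dv$.

\begin{theorem}\label{Thm:profile}
For any $d\ge1$, any jump rate satisfying \eqref{H} and any $\theta\in\R$,
\[
\lim_{N\to\infty}d_N\Big(\frac{d}{2\kappa}\log N+\theta\Big)=\erf\Big(\frac{A_*e^{-\kappa\theta}}{\sqrt8\,\sigma}\Big).
\]
Equivalently, for every $0<\delta<1$,
\[
\tmix(\delta)=\frac{d}{2\kappa}\log N+\frac1\kappa\log\frac{A_*}{\sqrt8\,\sigma\erf^{-1}(\delta)}+o(1).
\]
\end{theorem}

\begin{theorem}\label{Thm:slow}
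If \eqref{H} fails, then for every $0<\delta<1/2$ we have $\tmix(\delta)\ge N^{1/(100(d+1))}$ for all large $N$.
Thus $\tmix(1/4)=O(\log N)$ if and only if \eqref{H} holds.
\end{theorem}

As an illustration take the rate of \cite{DMFL}, averaged over the unit vectors $\eb_1,\dots,\eb_d$:
\[
c(x,\eta)=\frac1d\sum_{i=1}^d\big(1-\gamma\eta(x)\eta(x+\eb_i)\big)\big(1-\gamma\eta(x)\eta(x-\eb_i)\big),\qquad -1<\gamma<1.
\]
It is attractive only for $\gamma\ge0$.
Since $R(\rho)=-2(1-2\gamma)\rho-2\gamma^2\rho^3$, condition \eqref{H} says that $\gamma<1/2$, and then
\[
\tmix(\delta)=\frac1{2(1-2\gamma)}\log\frac{(1-2\gamma)N^{d/2}}{\sqrt8\,(1-\gamma)\erf^{-1}(\delta)}+o(1).
\]

We now compare these results with earlier ones.
On bounded time intervals the empirical density converges to the solution of $\partial_t\rho=\frac12\Delta\rho+R(\rho)$ \cite{DMFL,KOV}.
For attractive rates with $\max R'<0$, a condition stronger than \eqref{H}, the bound $\tmix(\delta)\le|\max R'|^{-1}\log(N/\delta)+C$ is proved in \cite{TT} for $d=1$, and the exact constant is asked for there.
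The strongest previous result known to us is due to Tran \cite{Tr}, who introduced \eqref{H} as the high-temperature regime and also assumes attractiveness.
For $d=1,2$ he proves $\tmix(\delta)=\frac d{2\kappa}\log N+O(\log\log N)$.
For $d\ge3$ he proves
\[
\frac1\kappa\log N-C\le \tmix(\delta)\le\frac d\kappa\log N+C\sqrt{\log N},
\]
and states cutoff as an open problem.
Theorem \ref{Thm:profile} solves this problem, removes attractiveness, and replaces the error $O(\log\log N)$ by the exact profile.
In the opposite direction, Tsunoda \cite{Ts} has an exponential lower bound for $d=1$ when a primitive of $-R$ has at least two local minima.
Theorem \ref{Thm:slow} is much weaker in that case, but it covers all dimensions and the critical models.
For the SSEP without flips, see \cite{La} for the Gaussian profile in $d=1$, and \cite{Ch,HKS} for higher dimensions.

Without attractiveness there is no monotone coupling.
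We follow instead the discrete gradient of $P_tg$, in the manner of the Bakry-\'Emery calculus \cite{BGL}.
The main new estimate is a \emph{smoothing lemma}: changing one initial spin changes the law at time $1$ by $O(n^{-1/2})$ in total variation.
To prove it we move the discrepancy $d$ times to a neighbor carrying the same spin, which is invisible in the configuration.
This takes the place of the anti-concentration argument in \cite{Tr}, where recurrence of the simple random walk (SRW) is used.
The lemma also shows that second derivatives are negligible.
The gradient therefore follows the linearized reaction-diffusion equation and decays at rate $\kappa$, although individual influences have both signs.
Finally we show that, in the cutoff window, changing the initial density tilts the law by an exponential of the magnetization. This forces the Gaussian profile.

Several ideas are borrowed.
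Combining a contraction with a regularization step is a known route to cutoff \cite{LLP,CF,PS}.
Updates that ignore the configuration are central in \cite{LS,Tr}.
The comparison with product measures along the hydrodynamic equation is modelled on Yau's method \cite{Y}.
Lemmas \ref{Lem:replacement} and \ref{Lem:BG} are forms of the classical replacement lemma and Boltzmann-Gibbs principle \cite{KL}.

\begin{example}[The Chafee-Infante model]
Let $d=1$. Let $c(x,\eta)$ be $a_0$, $a_2$ or $a_1$ according as none, one or both of the neighbors of $x$ agree with $\eta(x)$, where $a_0,a_1,a_2>0$ are arbitrary.
Then $R(\rho)=-\kappa\rho-(2a_1-\kappa)\rho^3$ with $\kappa=(3a_1+2a_2-a_0)/2$.
Mixing is rapid exactly when $a_0<3a_1+2a_2$, and Theorem \ref{Thm:profile} then holds with $A_*/\sigma=\kappa/\sqrt{a_1(a_0+a_1+2a_2)}$.
\end{example}

\begin{remark}
We do not determine the order of the mixing time when \eqref{H} fails, and the exponent in Theorem \ref{Thm:slow} has not been optimized.
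Fluctuations of a critical model are studied in \cite{DL}.
\end{remark}

Section \ref{Sec:main} deduces Theorem \ref{Thm:profile} from four lemmas.
Section \ref{Sec:flow} proves the last two of them from the first two.
Section \ref{Sec:hydro} proves the second from the first, and then proves Theorem \ref{Thm:slow}.
Section \ref{Sec:smoothing} proves the first, the smoothing lemma.
The identities of Section \ref{Sec:tags} and the standard facts in Appendices \ref{Sec:SRW} and \ref{Sec:PDE} rely on none of the four lemmas.

\medskip
{\bf Notation}:
We always take $N$ large, and put $\eps:=N^{-1/6}$ and $\alpha:=5d/4$.
The letter $C$ stands for varying constants that depend only on $d$, the jump rate and any local function under consideration.
The supremum norm over all variables is $\|\cdot\|$.
For a function $u$ on $\Z_N^d$ we put $\|\nabla u\|:=\max_{x\sim y}|u(x)-u(y)|$ and $\av u:=n^{-1}\sum_xu(x)$.
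We write $u^{(r)}(x)$ for the average of $u$ over the cube of radius $r:=\lceil N^{1/12}\rceil$ around $x$.
The \emph{stirring} is the process of permutations in which each edge is transposed at rate $N^2/2$, and $X_a(t)$ is the position at time $t$ of the \emph{label} that starts at $a\in\Z_N^d$.

\section{Proof of Theorem \ref{Thm:profile}}\label{Sec:main}

\subsection{Gradient estimates}
For $h:\Omega_N\to\R$ let
\[
D_xh(\eta):=\tfrac12\eta(x)\big(h(\eta)-h(\eta^x)\big),\qquad \Gc(h):=\sum_x(D_xh)^2 .
\]
The function $D_xh$ does not depend on $\eta(x)$, the operators $D_x$ commute, and $\|D_xh\|\le\|h\|$.
We write $\|Dh\|:=\max_x\|D_xh\|$ and $\|D^2h\|:=\max_{x,y}\|D_xD_yh\|$, and use the Wasserstein distance
\[
\W(\mu,\nu):=\frac1n\sup\{|\mu(g)-\nu(g)|:\|Dg\|\le1\}.
\]
A \emph{density} is a function $u:\Z_N^d\to[-1,1]$, and $\nu_u$ is the product measure with means $u(x)$.
In particular every configuration is a density.
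The map $u\mapsto\nu_u(h)$ is affine in each $u(x)$, with partial derivative $\nu_u(D_xh)$.
Hence $\W(\nu_u,\nu_v)\le\|u-v\|$.
We denote by $u_t=\Phi_tu$ the solution of
\begin{equation}\label{Eq:PDE}
\partial_tu_t(x)=\frac{N^2}2\sum_{y\sim x}\big(u_t(y)-u_t(x)\big)+R(u_t(x)),\qquad u_0=u.
\end{equation}

\begin{lemma}[Smoothing lemma]\label{Lem:smoothing}
For any jump rate, any $g:\Omega_N\to\R$ and $0<t\le1$,
\begin{align}
\|DP_tg\|&\le Ct^{-\alpha}n^{-1/2}\|\Gc(g)\|^{1/2},\label{Eq:S1}\\
\|DP_tg\|&\le Ct^{-\alpha-1/2}n^{-1/2}\|g\|,\label{Eq:S2}\\
\|D^2P_\eps g\|&\le C\eps\|Dg\|.\label{Eq:S3}
\end{align}
\end{lemma}

\begin{lemma}\label{Lem:hydro}
For any jump rate, any density $u$ and $t\ge N^{-1/12}$,
\begin{equation}\label{Eq:hydro1}
\W(\nu_uP_t,\nu_{u_t})\le Ce^{Ct}N^{-1/12}.
\end{equation}
Under \eqref{H} there is $\beta\in(0,1/24]$ such that, for all such $u$ and $t$,
\begin{equation}\label{Eq:hydro2}
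\W(\nu_uP_t,\nu_{u_t})\le CN^{-\beta}\quad\text{and}\quad\W(\pi_N,\nu_{\rho_*})\le CN^{-\beta}.
\end{equation}
\end{lemma}

\begin{lemma}\label{Lem:contraction}
Under \eqref{H}, $\|DP_tg\|\le Ce^{-\kappa t}\|Dg\|$ for all $g$ and $0\le t\le N^{\beta/2}$.
\end{lemma}

Lemma \ref{Lem:contraction} and \eqref{Eq:S2} already give $d_N(t)\le CN^{d/2}e^{-\kappa t}$ for $1\le t\le N^{\beta/2}$.
To get the profile we fix $\theta\in\R$. In the rest of this section and in Section \ref{Sec:score}, constants may depend on $\theta$, and
\[
t:=\frac{d}{2\kappa}\log N+\theta,\qquad \mu^\rho:=\nu_\rho P_t,\qquad m(\rho):=e^{-\kappa\theta}A(\rho).
\]
Let $M(\eta)$ be $n^{-1/2}\sum_x\eta(x)$ minus the constant that makes $\mu^{\rho_*}(M)=0$.

\begin{lemma}\label{Lem:score}
Assume \eqref{H}. Uniformly in $\rho\in[-1,1]$ and in $f$ with $\|f\|\le1$, we have $\mu^\rho(M)=m(\rho)+o(1)$, $\Var_{\mu^\rho}(M)\le C$, and
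\begin{equation}\label{Eq:score}
\partial_\rho\mu^\rho(f)=\frac{m'(\rho)}{\sigma^2}\,\mu^\rho\big(f\cdot(M-m(\rho))\big)+o(1).
\end{equation}
\end{lemma}

\subsection{The limit profile}

\begin{proof}[Proof of Theorem \ref{Thm:profile}]
We first treat constant initial densities. Let
\[
\Lambda_\rho(x):=\exp\Big(\frac{m(\rho)x-m(\rho)^2/2}{\sigma^2}\Big),
\]
the density of $\mathcal N(m(\rho),\sigma^2)$ with respect to $\mathcal N(0,\sigma^2)$.
Fix $\ell\ge2$, and let $f$ be bounded by $1$ and vanish where $|M|>\ell$.
Since $\partial_\rho\log\Lambda_\rho(x)=\sigma^{-2}m'(\rho)(x-m(\rho))$, applying \eqref{Eq:score} to the bounded function $f/\Lambda_\rho(M)$ gives
\[
\frac{d}{d\rho}\,\mu^\rho\big(f/\Lambda_\rho(M)\big)=o(1).
\]
We integrate from $\rho_*$, where $\Lambda_{\rho_*}=1$, and then replace $f$ by $f\Lambda_\rho(M)$. Uniformly in $\rho$ and in such $f$,
\begin{equation}\label{Eq:tilt}
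\mu^\rho(f)=\mu^{\rho_*}\big(f\Lambda_\rho(M)\big)+o(1).
\end{equation}

By Lemma \ref{Lem:score}, $\mu^\rho(|M|>\ell-1)\le C\ell^{-2}$ for all $\rho$.
Let $\lambda$ be a subsequential limit of the law of $M$ under $\mu^{\rho_*}$.
In \eqref{Eq:tilt} take for $f$ a continuous function of $M$ lying between the indicators of $\{|M|\le\ell-1\}$ and $\{|M|\le\ell\}$.
Letting $N\to\infty$ and then $\ell\to\infty$, we find $\int\Lambda_\rho\,d\lambda=1$ for every $\rho$.
The range of $m$ is a neighborhood of $0$, so $\lambda$ has the Laplace transform of $\mathcal N(0,\sigma^2)$ near $0$. Hence $\lambda=\mathcal N(0,\sigma^2)$.
Again by \eqref{Eq:tilt},
\[
2\|\mu^\rho-\mu^{\rho_*}\|_{\TV}=\mu^{\rho_*}\big(|\Lambda_\rho(M)-1|\,\mathbf 1_{\{|M|\le\ell\}}\big)+O(\ell^{-2})+o(1).
\]
The functions $\Lambda_\rho$ are equicontinuous on $[-\ell,\ell]$. We conclude that, uniformly in $\rho$,
\begin{equation}\label{Eq:constant}
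\|\mu^\rho-\mu^{\rho_*}\|_{\TV}\longrightarrow\big\|\mathcal N(m(\rho),\sigma^2)-\mathcal N(0,\sigma^2)\big\|_{\TV}=\erf\Big(\frac{|m(\rho)|}{\sqrt8\,\sigma}\Big).
\end{equation}

We pass to general initial configurations.
For fixed $T\ge0$, Lemma \ref{Lem:contraction} and \eqref{Eq:S2} give $\|DP_{t-T}f\|\le Ce^{\kappa T}\|f\|/n$. Thus for any probability measures $\mu,\nu$,
\begin{equation}\label{Eq:WTV}
\|\mu P_{t-T}-\nu P_{t-T}\|_{\TV}\le Ce^{\kappa T}\,\W(\mu,\nu).
\end{equation}
With $T=0$ and \eqref{Eq:hydro2} this shows that $\|\pi_N-\mu^{\rho_*}\|_{\TV}\to0$.
Now let $T\ge1$ and $\eta\in\Omega_N$.
By Lemma \ref{Lem:PDE} there is $\rho\in[-1,1]$ with $\|\Phi_T\eta-\varphi_T(\rho)\|\le CT^{-1/2}e^{-\kappa T}$.
Using \eqref{Eq:hydro2} for both $\eta$ and $\rho$, and then \eqref{Eq:WTV}, we obtain
\[
\|P_t(\eta,\cdot)-\mu^\rho\|_{\TV}\le CT^{-1/2}+Ce^{\kappa T}N^{-\beta}.
\]
Let $N\to\infty$ and then $T\to\infty$. It follows that $\limsup d_N(t)$ is at most the maximum over $\rho$ of the limit in \eqref{Eq:constant}.
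Since $A$ is increasing, this maximum is attained at $\rho=1$ or $\rho=-1$.
The measures $\nu_{\pm1}$ are point masses, so the matching lower bound holds too.
The formula for $\tmix(\delta)$ follows because $d_N$ is non-increasing.
\end{proof}

\section{Proof of Lemmas \ref{Lem:contraction} and \ref{Lem:score}}\label{Sec:flow}

\subsection{The process with tags}\label{Sec:tags}
In this subsection \eqref{H} is not assumed.
A state with $k\in\{0,1,2\}$ \emph{tags} is $Z=(\mathbf x,\eta)\in(\Z_N^d)^k\times\Omega_N$.
Let $Z^e$ be the state obtained by exchanging the ends of $e$, together with the spins and tags they carry.
Let $Q_t$ be the semigroup generated by
\[
\Lc H(Z):=L_GH(Z)+\frac{N^2}2\sum_e\big(H(Z^e)-H(Z)\big),
\]
where $L_G$ acts on $\eta$ only.
Tags do not influence the spins, distinct tags stay distinct, and $Q_t=P_t$ for $k=0$.
Put
\[
\Gamma(H):=\Lc(H^2)-2H\Lc H=4\sum_xc(x,\eta)(D_xH)^2+\frac{N^2}2\sum_e\big(H(Z^e)-H(Z)\big)^2.
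\]
Differentiating $Q_s((Q_{t-s}H)^2)$ in $s$ gives the variance formula
\begin{equation}\label{Eq:var}
Q_t(H^2)-(Q_tH)^2=\int_0^tQ_s\Gamma(Q_{t-s}H)\,ds.
\end{equation}

We regard $DH(\mathbf x,y,\eta):=D_yH(\mathbf x,\eta)$ as a function with one more tag.
Conversely, $\av G$ denotes the average of $G$ over the position of the last tag.
Exchanges permute these positions, so $\av{\Lc G}=\Lc\av G$.
For the same reason $D$ commutes with the exchange part of $\Lc$.
For the flips we use $L_GH=\sum_zb(z,\cdot)D_zH$ and the product rule $D_y(fh)(\eta)=f(\eta)D_yh(\eta)+D_yf(\eta)h(\eta^y)$. Altogether,
\begin{equation}\label{Eq:commute}
D\Lc H=(\Lc+B)DH,\qquad BG(\mathbf x,y,\eta):=\sum_{z}D_yb(z,\eta)\,G(\mathbf x,z,\eta^y).
\end{equation}
Only sites $z$ within distance $K$ of $y$ contribute, so $\|BG\|\le C\|G\|$.
Duhamel's formula and Gronwall's inequality yield
\begin{equation}\label{Eq:crude}
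\|DQ_tH\|\le e^{Ct}\|DH\|\quad(t\ge0),\qquad \|DQ_tH-Q_tDH\|\le Ct\|DH\|\quad(t\le1).
\end{equation}

Given $h:\Omega_N\to\R$ and an edge $e=\{x,y\}$, write $h=h^0+h^x\eta(x)+h^y\eta(y)+h^{xy}\eta(x)\eta(y)$, with coefficients depending on the other spins.
Set $S_eh:=|h^x-h^y|$ and $\Sc(h):=N^2\sum_e(S_eh)^2$.
By inspection, $|h(\eta^e)-h(\eta)|\le2S_eh$ and
\begin{equation}\label{Eq:Se}
|D_yh(\eta^e)-D_xh(\eta)|=S_eh,\qquad |D_yh(\eta)-D_xh(\eta)|\le S_eh+2\|D^2h\|.
\end{equation}
In particular,
\begin{equation}\label{Eq:Gamma}
\Gamma(h)\le4c_1\Gc(h)+2\Sc(h),\qquad n\av{\Gamma(Dh)}\ge\Sc(h)+4c_0\sum_{x,y}(D_xD_yh)^2.
\end{equation}
From now on, a function with time index $s$ inside an expectation is evaluated at $\eta_s$.

\begin{lemma}\label{Lem:Bochner}
Let $h_s:=P_{t-s}g$ and $F_s:=Dh_s$ for $0\le s\le t$. For any initial distribution,
\begin{equation}\label{Eq:flow}
\frac{d}{ds}\E\av{F_s}=-\E\av{BF_s},\qquad \frac d{ds}\E\av{F_s^2}=\E\av{\Gamma(F_s)-2F_sBF_s},
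\end{equation}
and
\begin{equation}\label{Eq:Bochner}
\sup_{0\le s\le t}\E\,\Gc(h_s)+\int_0^t\E\,\Sc(h_s)\,ds\le2e^{Ct}\,\E\,\Gc(g)(\eta_t).
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{Eq:commute}, $\partial_sF_s=-(\Lc+B)F_s$. Together with $\av{\Lc G}=L_N\av G$ this gives \eqref{Eq:flow}.
Next, $|F_s(y,\eta^x)|\le|F_s(y,\eta)|+2|D_xD_yh_s(\eta)|$, so Young's inequality gives
\[
2n|\av{F_sBF_s}|\le C\Gc(h_s)+4c_0\sum_{x,y}(D_xD_yh_s)^2.
\]
Since $\Gc(h_s)=n\av{F_s^2}$, \eqref{Eq:Gamma} and \eqref{Eq:flow} imply $\frac d{ds}\E\,\Gc(h_s)\ge\E\,\Sc(h_s)-C\,\E\,\Gc(h_s)$.
Multiply by $e^{Cs}$ and integrate.
\end{proof}

\subsection{A replacement lemma}
We assume \eqref{H} for the rest of Section \ref{Sec:flow}.

\begin{lemma}\label{Lem:replacement}
Let $t\ge1$, and suppose that $\|DP_vg\|\le e^{-\kappa v}$ for $0\le v\le t$.
Put $G_s:=e^{\kappa(t-s)}DP_{t-s}g$ and start the process from $\nu_u$.
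Then for $j\in\{1,2\}$ and any local function $\phi$,
\begin{align}
\int_0^t\big|\E\av{(\phi-\bar\phi(u_s))G_s^j}\big|\,ds&\le CtN^{-\beta},\label{Eq:R1}\\
\int_0^t\big|\E\av{G_s^{j-1}BG_s-R'(u_s)G_s^j}\big|\,ds&\le CtN^{-\beta}.\label{Eq:R2}
\end{align}
\end{lemma}

\begin{proof}
We have $\|DG_s\|\le\|G_s\|\le1$, and \eqref{Eq:S3} gives $\|DG_s\|\le C\eps$ for $s\le t-\eps$.
On every interval of length at most $1$, \eqref{Eq:Bochner} bounds the integral of $e^{2\kappa(t-s)}\E\,\Sc(P_{t-s}g)$ by $Cn$.
Let
\[
\Rc(G)(\eta):=\frac1n\sum_{e=\{x,y\}}|G(x,\eta)-G(y,\eta)|.
\]
By \eqref{Eq:Se} and the Cauchy-Schwarz inequality,
\begin{equation}\label{Eq:rough}
\int_0^t\big(\|DG_s\|+\E\,\Rc(G_s)\big)ds\le Ct(\eps+N^{-1})\le Ct\eps.
\end{equation}

Put $\psi_s(x,\eta):=\phi(x,\eta)-\bar\phi(u_s(x))$.
Averaging over cubes is self-adjoint, and it changes $G_s^j$ by at most $Cr\Rc(G_s)$ in the norm $\av{|\cdot|}$. Therefore
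\[
|\av{\psi_sG_s^j}|\le\av{|\psi_s^{(r)}|}+Cr\Rc(G_s).
\]
Under $\nu_{u_s}$ the variables $\psi_s(x,\cdot)$ have a bounded range of dependence and means $O(\|\nabla u_s\|)$.
Hence $\nu_{u_s}\av{|\psi_s^{(r)}|}\le Cr^{-1/2}+C\|\nabla u_s\|$.
Moreover $\|D\av{|\psi_s^{(r)}|}\|\le C/n$.
By \eqref{Eq:hydro2} and \eqref{Eq:PDEbasic}, $\E\av{|\psi_s^{(r)}|}\le CN^{-\beta}$ for $s\ge N^{-1/12}$.
The times $s<N^{-1/12}$ contribute $O(N^{-1/12})$, and $r\eps\le2N^{-1/12}$. This proves \eqref{Eq:R1}.

Let $w(y,\eta):=\sum_zD_yb(z,\eta)$.
This is the translate of a local function, and $\bar w(\rho)=\sum_y\nu_\rho(D_yb(0,\cdot))=R'(\rho)$.
By the definition of $B$,
\[
\av{|BG_s-wG_s|}\le C\big(\|DG_s\|+\Rc(G_s)\big).
\]
So \eqref{Eq:R2} follows from \eqref{Eq:rough} and from \eqref{Eq:R1} with $\phi=w$.
\end{proof}

\subsection{The contraction}

\begin{proof}[Proof of Lemma \ref{Lem:contraction}]
Let $g$ be non-constant, and normalize it so that the maximum of $e^{\kappa v}\|DP_vg\|$ over $0\le v\le N^{\beta/2}$ is $1$.
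We have to show that $\|Dg\|\ge1/C$.

Take $1\le t\le N^{\beta/2}$ and start from a configuration $u=\eta$.
With $G_s$ as in Lemma \ref{Lem:replacement}, let $y(s):=\E\av{G_s^2}$.
By \eqref{Eq:flow}, $\Gamma\ge0$, \eqref{Eq:R2} and the bound $\|u_s-\rho_*\|\le Ce^{-\kappa s}$ of Lemma \ref{Lem:PDE},
\[
y'(s)\ge-2\,\E\av{(\kappa+R'(u_s))G_s^2}-\mathcal E(s)\ge-Ce^{-\kappa s}y(s)-\mathcal E(s),
\]
where $\mathcal E\ge0$ and $\int_0^t\mathcal E(s)\,ds\le CN^{-\beta/2}$.
As $e^{-\kappa s}$ is integrable and $y(t)\le\|Dg\|^2$, Gronwall's inequality gives
\[
e^{2\kappa t}n^{-1}\Gc(P_tg)(\eta)=y(0)\le C\big(\|Dg\|^2+N^{-\beta/2}\big).
\]
This holds for every $\eta$. By \eqref{Eq:S1}, for $v=t+1$,
\[
e^{2\kappa v}\|DP_vg\|^2\le C\big(\|Dg\|^2+N^{-\beta/2}\big).
\]
By \eqref{Eq:crude} the same bound holds for $v\le2$.
Maximizing over $v$, we get $1\le C(\|Dg\|^2+N^{-\beta/2})$, which proves the claim for large $N$.
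\end{proof}

\subsection{Dependence on the initial density}\label{Sec:score}
We return to the notation of Lemma \ref{Lem:score} and start the process from $\nu_\rho$.
All error terms are uniform in $\rho$. First, for $0\le T\le s\le t$ and any $g$,
\begin{equation}\label{Eq:Poincare}
\Var g(\eta_s)\le Ce^{CT}\,\E\,\Gc(g)(\eta_s)+Ce^{-2\kappa T}n\|Dg\|^2.
\end{equation}
Indeed, by \eqref{Eq:var} the left-hand side equals $\Var_{\nu_\rho}(P_sg)+\int_0^s\E\,\Gamma(P_{s-v}g)(\eta_v)\,dv$.
The first term is at most $n\|DP_sg\|^2$ by the Efron-Stein inequality.
We estimate the integral by \eqref{Eq:Gamma} and \eqref{Eq:Bochner}.
The interval $[s-T,s]$ gives the first term of \eqref{Eq:Poincare}.
An interval of length at most $1$ ending at $v$ gives at most $Cn\|DP_{s-v}g\|^2$.
Lemma \ref{Lem:contraction} and a geometric sum over $[0,s-T]$ complete the proof.
Taking $T=0$, we have in particular $\Var g(\eta_s)\le Cn\|Dg\|^2$.

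\begin{lemma}\label{Lem:BG}
Let $V:=L_NM+\kappa M$. For fixed $T$,
\[
\Var\int_{t-T}^te^{-\kappa(t-s)}V(\eta_s)\,ds=o(1).
\]
\end{lemma}

\begin{proof}
For $I\subset\Z_N^d$ let $\bar\eta_I:=\prod_{x\in I}(\eta(x)-\rho_*)$ and $V_I:=n^{-1/2}\sum_x\bar\eta_{x+I}$.
Up to a constant, $V=n^{-1/2}\sum_x(b(x,\eta)+\kappa\eta(x))$.
Expand $b(0,\eta)+\kappa\eta(0)$ in the functions $\bar\eta_I$.
The coefficients with $|I|=1$ add up to $R'(\rho_*)+\kappa=0$.
So it suffices to prove the lemma for $V_I$ in place of $V$, with a fixed set $I$ of size at least $2$.

If $\psi$ depends on at most $k$ spins, wherever they are, then
\begin{equation}\label{Eq:translates}
\Big\|D\sum_x\psi(\eta_{\cdot+x})\Big\|\le k\|\psi\|.
\end{equation}
Hence $\|DV_{I'}\|+\|DL_GV_{I'}\|\le Cn^{-1/2}$ for all $I'$ with $|I'|=|I|$.
By the self-duality of the stirring, $U_v:=e^{vN^2L_E}V_I$ is the expectation of $V_{I'}$ over the random set $I'=\{X_a(v):a\in I\}$.
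Take $v=1/N$. From $P_vV_I-U_v=\int_0^vP_{v-v'}L_GU_{v'}\,dv'$ and \eqref{Eq:crude} we get
\begin{equation}\label{Eq:Uv}
\|D(P_vV_I-U_v)\|\le CN^{-1}n^{-1/2}.
\end{equation}
If $I''$ is an independent copy of $I'$, then $\Gc(U_v)$ is the expectation of
\[
\frac1n\sum_x\sum_{y'\in I',\,y''\in I''}\bar\eta_{(x-y'+I')\setminus\{x\}}\;\bar\eta_{(x-y''+I'')\setminus\{x\}}.
\]
This expression is bounded, and by \eqref{Eq:translates} its gradient is at most $C/n$.
Its mean under $\nu_{\rho_*}$ vanishes unless $I''$ is a translate of $I'$.
Given $I'$, that event forces the difference of two given labels into a set of at most $|I|^2$ points, so it has probability at most $CN^{-1/2}$ by Lemma \ref{Lem:pair}.
Therefore, uniformly in $t/2\le s\le t$,
\[
\E\,\Gc(U_v)(\eta_s)\le CN^{-1/2}+C\,\W(\nu_\rho P_s,\nu_{\rho_*})=o(1),
\]
by \eqref{Eq:hydro2} and Lemma \ref{Lem:PDE}.
By \eqref{Eq:Uv}, the same is true of $P_vV_I$.
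Using \eqref{Eq:Poincare} with an arbitrarily large fixed $T$, we get $\Var P_vV_I(\eta_s)=o(1)$.
We also have $\Var V_I(\eta_s)\le C$. For $t/2\le s\le s'-v$ and $s'\le t$, the Markov property now gives
\[
\Cov\big(V_I(\eta_s),V_I(\eta_{s'})\big)=\Cov\big(V_I(\eta_s),P_vV_I(\eta_{s'-v})\big)=o(1).
\]
The pairs of times with $|s-s'|<v$ contribute $O(Tv)$ to the variance of the integral.
\end{proof}

\begin{proof}[Proof of Lemma \ref{Lem:score}]
Since $D_xM=n^{-1/2}$, we have $\Var M(\eta_s)\le C$ for all $s\le t$.

Fix $\tau\in[0,1]$, and let $f$ be a function with $\|DP_\tau f\|=O(n^{-1/2})$. Put
\[
G_s:=n^{1/2}e^{\kappa(t-s)}DP_{t-s}f,\qquad 0\le s\le t-\tau.
\]
By Lemma \ref{Lem:contraction}, $G_s$ is bounded, and Lemma \ref{Lem:replacement} applies to a constant multiple of $n^{1/2}P_\tau f$, with time $t-\tau$ and $u_s=\varphi_s(\rho)$.
Let $J_s:=\exp\int_0^s(\kappa+R'(\varphi_v(\rho)))\,dv$.
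By Lemma \ref{Lem:PDE} it is bounded and converges to $A'(\rho)$. By \eqref{Eq:flow},
\[
\frac d{ds}\big(J_s\E\av{G_s}\big)=-J_s\,\E\av{BG_s-R'(u_s)G_s}.
\]
So \eqref{Eq:R2} gives $J_s\E\av{G_s}=\E\av{G_0}+o(1)$.
On the other hand, $\partial_\rho\mu^\rho(f)=n\,\nu_\rho\av{DP_tf}=e^{-\kappa\theta}\E\av{G_0}$. Hence
\begin{equation}\label{Eq:response}
\partial_\rho\mu^\rho(f)=m'(\rho)\,\E\av{G_s}+o(1)\qquad\text{uniformly in } t/2\le s\le t-\tau.
\end{equation}
For $f=M$, $\tau=0$ and $s=t$ we have $G_t=1$.
Integrating from $\rho_*$ yields $\mu^\rho(M)=m(\rho)+o(1)$.

Now let $\|f\|\le1$. By \eqref{Eq:S2} we may take any fixed $\tau\in(0,1]$, and $\tau=1$ shows that $|\partial_\rho\mu^\rho(f)|\le C$.
Fix also $T>1$, and define
\[
\Mc_s:=M(\eta_s)-\int_0^sL_NM(\eta_v)\,dv,\qquad \Ic:=\int_{t-T}^{t-\tau}e^{-\kappa(t-s)}\,d\Mc_s.
\]
Exchanges do not change $M$.
Thus the predictable covariation of the martingales $\Mc_s$ and $P_{t-s}f(\eta_s)$ has density
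\[
4n^{-1/2}\sum_xc(x,\eta_s)D_xP_{t-s}f(\eta_s)=4e^{-\kappa(t-s)}\av{cG_s}(\eta_s).
\]
Using \eqref{Eq:R1} with $\phi=c$, then \eqref{Eq:response} and $\sigma^2=2\bar c(\rho_*)/\kappa$, we obtain
\begin{align}
m'(\rho)\,\E[f(\eta_t)\Ic]&=4m'(\rho)\int_{t-T}^{t-\tau}e^{-2\kappa(t-s)}\E\av{cG_s}\,ds\notag\\
&=\sigma^2\big(e^{-2\kappa\tau}-e^{-2\kappa T}\big)\partial_\rho\mu^\rho(f)+o(1).\label{Eq:fI}
\end{align}
Integration by parts gives
\[
M(\eta_t)-\Ic=e^{-\kappa T}M(\eta_{t-T})+\int_{t-\tau}^te^{-\kappa(t-s)}d\Mc_s+\int_{t-T}^te^{-\kappa(t-s)}V(\eta_s)\,ds.
\]
The three terms have variances at most $Ce^{-2\kappa T}$, $C\tau$ and $o(1)$.
For the second, the predictable variation of $\Mc$ has density $4\av c\le4c_1$. For the third we use Lemma \ref{Lem:BG}.
Since $\E\,\Ic=0$, \eqref{Eq:fI} shows that
\[
\big|\sigma^2\partial_\rho\mu^\rho(f)-m'(\rho)\Cov_{\mu^\rho}(f,M)\big|\le C\big(e^{-\kappa T}+\sqrt\tau\big)+o(1),
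\]
with $C$ independent of $T$ and $\tau$.
Letting $N\to\infty$, and then $T\to\infty$ and $\tau\to0$, proves \eqref{Eq:score}.
\end{proof}

\section{Proof of Lemma \ref{Lem:hydro} and Theorem \ref{Thm:slow}}\label{Sec:hydro}

\begin{proof}[Proof of Lemma \ref{Lem:hydro}]
Since $\nu_u(h)$ is affine in each coordinate of $u$, exchanging $u(x)$ and $u(y)$ changes it by
\[
(u(y)-u(x))\,\nu_u(D_xh-D_yh)-(u(y)-u(x))^2\,\nu_u(D_xD_yh).
\]
Summing over the edges,
\[
\nu_u(N^2L_Eh)=\frac{N^2}2\sum_x\sum_{y\sim x}(u(y)-u(x))\,\nu_u(D_xh)+O\big(nN^2\|\nabla u\|^2\|D^2h\|\big).
\]
Resampling the spins on which $b(x,\cdot)$ depends changes $D_xh$ by at most $C\|D^2h\|$.
Also $\nu_u(b(x,\cdot))=R(u(x))+O(\|\nabla u\|)$. Hence
\[
\nu_u(L_Gh)=\sum_xR(u(x))\,\nu_u(D_xh)+O\big(n\|D^2h\|+n\|\nabla u\|\|Dh\|\big).
\]

Let $\|Dg\|\le1$ and $h_s:=P_{t-s}g$. By \eqref{Eq:PDE} the main terms cancel in $\frac d{ds}\nu_{u_s}(h_s)$, so
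\[
\frac1n|\nu_{u_t}(g)-\nu_u(P_tg)|\le C\int_0^t\Big((1+N^2\|\nabla u_s\|^2)\|D^2h_s\|+\|\nabla u_s\|\|Dh_s\|\Big)ds.
\]
By \eqref{Eq:crude}, $\|D^2h_s\|\le\|Dh_s\|\le e^{Ct}$.
By \eqref{Eq:S3}, $\|D^2h_s\|\le C\eps e^{Ct}$ for $s\le t-\eps$.
By \eqref{Eq:PDEbasic}, $N^2\|\nabla u_s\|^2\le C\min\{N^2,1+1/s\}$, which is at most $CN^{1/12}$ for $s\ge t-\eps$.
The integral is thus at most
\[
Ce^{Ct}\big(\eps(t+\log N)+\eps N^{1/12}+(1+t)/N\big),
\]
and \eqref{Eq:hydro1} follows.

Assume \eqref{H}. Choose $\beta_1>0$ so that the bound in \eqref{Eq:hydro1} is at most $CN^{-1/24}$ for $t\le t_1:=\beta_1\log N$, and let $\beta:=\min\{1/24,\kappa\beta_1\}$.
By Lemma \ref{Lem:PDE}, $\|u_t-\rho_*\|\le CN^{-\beta}$ for $t\ge t_1$.
Hence $\W(P_{t_1}(\eta,\cdot),\nu_{\rho_*})\le CN^{-\beta}$ for every $\eta$.
By convexity of $\W$, the same bound holds for $\pi_N$, and for $\nu_uP_t$ whenever $t\ge t_1$. This gives \eqref{Eq:hydro2}.
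\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm:slow}]
We show that the densities $U_j:=\Phi_1\eta_j$, $j=0,1,\dots$, almost follow the map $\Phi_1$.
Fix the initial configuration $\eta$, and let $g(\xi):=\sum_x|\xi^{(r)}(x)-\Phi_2\eta(x)|$.
Then $\|Dg\|\le1$, and every density $v$ with $\|\nabla v\|\le C/N$ satisfies
\[
n^{-1}\nu_v(g)=\av{|v-\Phi_2\eta|}+O(N^{-1/24}).
\]
By \eqref{Eq:PDEbasic} this applies to $v=\Phi_2\eta$ and to $v=\Phi_1\eta_1$.
We compute $n^{-1}\E g(\eta_2)$ by \eqref{Eq:hydro1} in two ways, once with $t=2$, and once with $t=1$ conditionally on $\eta_1$. The result is
\[
\E\av{|U_1-\Phi_1U_0|}\le CN^{-1/24}.
\]
A bounded function $v$ with $\|\nabla v\|\le C/N$ satisfies $\|v\|^{d+1}\le C\av{|v|}$, as one sees by summing over a cube around a maximum of $|v|$.
Put $\zeta:=N^{-1/(96(d+1))}$. Jensen's inequality and the Markov property give $\E\|U_{j+1}-\Phi_1U_j\|\le C\zeta^4$ for all $j$.
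So with probability at least $1-C\zeta$ these differences are at most $\zeta^2$ for all $j\le1/\zeta$. On that event, by \eqref{Eq:PDEbasic},
\begin{equation}\label{Eq:minU}
\min U_{j+1}\ge\varphi_1(\min U_j)-\zeta^2\qquad(j\le1/\zeta).
\end{equation}

Let $\rho_-\le\rho_+$ be the smallest and the largest zero of $R$ in $[-1,1]$. They lie in $(-1,1)$, and $R'(\rho_\pm)\le0$.
If $\rho_-<\rho_+$, put $q_\pm:=\rho_\pm\mp\zeta$.
Otherwise $R'(\rho_+)=0$ because \eqref{H} fails, and we put $q_\pm:=\rho_+$.
In both cases $q_-\le q_+$.
Since $\varphi_1(\rho_+)=\rho_+$ and $\varphi_1'(\rho_+)=e^{R'(\rho_+)}$, in both cases
\[
\varphi_1(\rho)\ge\rho-C_1\zeta^2\qquad\text{for }\rho\in[q_+,q_++\zeta],
\]
with a constant $C_1$.
Start from the configuration with all spins $+1$, so that $\min U_0=\varphi_1(1)\ge q_++\zeta$.
As $\varphi_1$ is increasing, \eqref{Eq:minU} gives by induction
\[
\min U_j\ge q_++\zeta-j(C_1+1)\zeta^2>q_+\qquad\text{for } j\le j_N:=\lfloor1/((C_1+2)\zeta)\rfloor.
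\]
Symmetrically, starting from all spins $-1$ we have $\max U_{j_N}<q_-$ with probability $1-o(1)$, after enlarging $C_1$ if needed.
These are disjoint events for $\eta_{j_N}$.
The two laws at time $j_N$ are therefore at total-variation distance $1-o(1)$, and $d_N(j_N)\ge1/2-o(1)$.
Since $j_N\ge N^{1/(100(d+1))}$ for large $N$, the theorem follows.
\end{proof}

\section{Smoothing lemma: Proof of Lemma \ref{Lem:smoothing}}\label{Sec:smoothing}

In this section \eqref{H} is not assumed.
The key point is that the last tag is well spread out even when the spins and the other tag are known.

\begin{lemma}\label{Lem:spread}
Let $H$ be a function with one or two tags, and let $0<t\le1$. At every state with distinct tags,
\[
|Q_tH|\le Ct^{-\alpha}\big(Q_t\av{H^2}\big)^{1/2}+Ct\|H\|,
\]
where $Q_t\av{H^2}$ is evaluated at the same state with the last tag removed.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{Lem:smoothing}]
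Let $\lambda(t):=\|DP_tg\|$ and $q:=n^{-1/2}\|\Gc(g)\|^{1/2}$.
For $t\le1/2$, \eqref{Eq:Bochner} gives $\av{(DP_tg)^2}\le Cq^2$.
By \eqref{Eq:crude} and Lemma \ref{Lem:spread},
\[
\lambda(2t)\le\|Q_tDP_tg\|+Ct\lambda(t)\le Ct^{-\alpha}q+Ct\lambda(t).
\]
Hence the finite number $\lambda_*:=\sup_{t\le t_0}t^\alpha\lambda(t)$ satisfies $\lambda_*\le Cq+Ct_0\lambda_*$.
For a small constant $t_0$ we get $\lambda_*\le Cq$.
This is \eqref{Eq:S1} for $t\le t_0$, and \eqref{Eq:crude} extends it to $t\le1$.

For $s\le t\le1$, \eqref{Eq:Bochner} gives $\Gc(P_tg)\le CP_s\Gc(P_{t-s}g)$.
Integrating in $s$ and using $4c_0\Gc\le\Gamma$ and \eqref{Eq:var}, we obtain $\Gc(P_tg)\le C\|g\|^2/t$.
Then \eqref{Eq:S2} follows by applying \eqref{Eq:S1} to $P_{t/2}g$ with time $t/2$.

For \eqref{Eq:S3}, let $F:=Dg$ and assume $\|F\|=1$.
Since $D_xD_x=0$, we only need $D_yD_xP_\eps g(\eta)$ for $y\ne x$.
By \eqref{Eq:crude} it equals $DQ_\eps F(x,y,\eta)+O(\eps)$.
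By \eqref{Eq:var} there is $s\in[\eps/2,\eps]$ such that $Q_s\Gamma(Q_{\eps-s}F)(x,\eta)\le2/\eps$.
Put $H:=DQ_{\eps-s}F$. Then $\|H\|\le1$ and $4c_0n\av{H^2}\le\Gamma(Q_{\eps-s}F)$.
By \eqref{Eq:crude} and Lemma \ref{Lem:spread},
\[
|DQ_\eps F(x,y,\eta)|\le|Q_sH(x,y,\eta)|+C\eps\le C\eps^{-\alpha-1/2}n^{-1/2}+C\eps.
\]
Finally, $\eps^{-\alpha-1/2}n^{-1/2}=N^{(2-7d)/24}\le\eps$.
\end{proof}

To prove Lemma \ref{Lem:spread} we use the following graphical construction.
Run the stirring, with the spins and tags carried by the labels.
Independently, give each label two Poisson clocks of rate $c_1$, with signs $+$ and $-$, and attach an independent uniform variable $\upsilon\in[0,1]$ to each ring.
When a clock rings at time $s$ and its label is at $x$, the spin at $x$ is flipped if it differs from the sign of the clock and $\upsilon\le c(x,\eta_{s-})/c_1$.
This produces the process $\{Z_s\}_{s\ge0}$ with generator $\Lc$.
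Call a ring \emph{oblivious} if $\upsilon\le c_0/c_1$.
After an oblivious ring the spin equals the sign of the clock, whatever the configuration was.

Let $\Theta H$ be $H$ evaluated with the last tag shifted by $\eb:=\eb_1$, the spins being unchanged.
For given $t$ define the Markov operator
\[
\bar Q:=\frac1t\int_t^{2t}Q_s\,\Theta\,Q_{3t-s}\,ds.
\]
The next lemma says that one shift can be inserted at the price of a factor $C/t$.
The one after it says that $d$ shifts are enough to spread out the tag.

\begin{lemma}\label{Lem:shift}
Let $N^{-2/5}\le t\le1/3$ and $0\le H\le1$. At every state with distinct tags,
\[
Q_{3t}H\le Ct^{-1}\bar QH+Ct.
\]
\end{lemma}

\begin{proof}
Start from $(x,y,\eta)$ with $x\ne y$. If there is only one tag, ignore everything that concerns $x$.
The last tag is at $Y_s:=X_y(s)$.
Let $\chi_s$ be the indicator that the site $Y_s+\eb$ carries the same spin as $Y_s$ and does not carry the other tag.
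When $\chi_s=1$, the exchange across $\{Y_s,Y_s+\eb\}$ has exactly the effect of shifting the last tag.
With $H_s:=Q_{3t-s}H$, it follows that
\[
\Gamma(H_s)(Z_s)\ge\tfrac12N^2\chi_s(\Theta H_s-H_s)^2(Z_s).
\]
By \eqref{Eq:var}, $\E\int_t^{2t}\chi_s(\Theta H_s-H_s)^2(Z_s)\,ds\le2N^{-2}$.
The Markov property, the Cauchy-Schwarz inequality and $H\ge0$ give
\begin{equation}\label{Eq:chi1}
\E\Big[H(Z_{3t})\int_t^{2t}\chi_s\,ds\Big]=\int_t^{2t}\E[\chi_sH_s(Z_s)]\,ds\le t\,\bar QH+\frac{\sqrt{2t}}N.
\end{equation}

It remains to bound $\int\chi_s\,ds$ from below.
Call a label \emph{good} if it has exactly one ring in $[0,2t]$, and this ring is oblivious, occurs in $[0,t]$, and has the sign $\eta(y)$.
Labels are good independently of each other and of the stirring, with probability $p:=c_0te^{-4c_1t}\ge t/C$.
Let $w_a$ be the amount of time in $[t,2t]$ that the label $a$ spends at $Y_s+\eb$, so that $\sum_aw_a=t$ and $w_y=0$.
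With probability at least $1-4c_1t$ the label $y$ has no ring in $[0,2t]$, and in that case
\[
\int_t^{2t}\chi_s\,ds\ge\sum_{a\text{ good}}w_a-w_x.
\]
By Lemma \ref{Lem:pair}, the same label is at $Y_s+\eb$ and at $Y_{s'}+\eb$ with probability at most $C(N^2|s-s'|)^{-1/2}$.
Hence $\E\sum_aw_a^2\le Ct^{3/2}/N$.
The same lemma gives $\E w_x\le Ct^{1/2}/N$.
Given the stirring, $\sum_{a\text{ good}}w_a$ has mean $pt$ and variance at most $p\sum_aw_a^2$.
Chebyshev's and Markov's inequalities, with deviation $pt/4$ in each, yield
\begin{equation}\label{Eq:chi2}
\Pb\Big(\int_t^{2t}\chi_s\,ds<\frac{pt}2\Big)\le Ct+\frac{C}{Nt^{3/2}}.
\end{equation}
By \eqref{Eq:chi1} and \eqref{Eq:chi2},
\[
Q_{3t}H\le\frac2p\,\bar QH+Ct+\frac{C}{Nt^{3/2}},
\]
and $N^{-1}t^{-3/2}\le t$ since $t\ge N^{-2/5}$.
\end{proof}

\begin{lemma}\label{Lem:collision}
For $0<t\le1/(3d)$ and $H\ge0$, we have $\bar Q^dH\le Ct^{-d/4}\big(Q_{3dt}\av{H^2}\big)^{1/2}$.
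\end{lemma}

\begin{proof}
The operator $\bar Q^d$ is realized by running the graphical construction up to time $3dt$ and shifting the last tag at independent times $s_1,\dots,s_d$, where $s_j$ is uniform in the window $[(3j-2)t,(3j-1)t]$.
The shifts affect neither the spins nor the other tag.
Let $v(z)$ be the conditional probability, given the graphical construction, that the last tag ends at $z$.
By the Cauchy-Schwarz inequality,
\[
\bar Q^dH\le\Big(n\,\E\sum_zv(z)^2\Big)^{1/2}\big(Q_{3dt}\av{H^2}\big)^{1/2}.
\]
Take two copies of the last tag that use the same stirring and independent shift times $(s_j)$ and $(s_j')$.
Let $\Delta_s$ be the difference of their positions, so that $\E\sum_zv(z)^2=\Pb(\Delta_{3dt}=0)$.
It suffices to bound this probability by $C(N^2t)^{-d/2}=Cn^{-1}t^{-d/2}$.

Given the shift times, $\Delta$ is a Markov chain on $\Z_N^d$.
At a shift time it is translated by $\pm\eb$.
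Between shift times it is the difference of two stirred points, which has symmetric jump rates and neither enters nor leaves $0$.
All its transition kernels are therefore doubly stochastic.

Suppose that $\Delta$ is nonzero at the end of some window, and consider the first such window.
It is followed by an interval of length $t$ without shifts.
By Lemma \ref{Lem:pair}, the conditional law of $\Delta$ at the end of that interval has all its atoms bounded by $C(N^2t)^{-d/2}$.
Doubly stochastic kernels preserve this bound up to time $3dt$.

In the remaining case $\Delta$ vanishes at both ends of each of the $d$ windows.
In the $j$-th window the first shift moves it to $\pm\eb$, and it must be at that same point just before the second shift.
By Lemma \ref{Lem:pair}, the conditional probability of this is at most
\[
C\,\E\big(N^2|s_j-s_j'|\big)^{-1/2}\le C(N^2t)^{-1/2}.
\]
This case thus has probability at most $C(N^2t)^{-d/2}$ as well.
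\end{proof}

\begin{proof}[Proof of Lemma \ref{Lem:spread}]
Replacing $H$ by $|H|/\|H\|$, we may assume $0\le H\le1$. We prove the bound at time $3dt\le1$.
If $t<N^{-2/5}$, then $n^{1/2}\le t^{-\alpha}$, and the pointwise inequality $H^2\le n\av{H^2}$ suffices.

Otherwise let $C_2$ be the constant in Lemma \ref{Lem:shift}, and define
\[
H_0:=H,\qquad H_j:=\min\{1,C_2t^{-1}\bar QH_{j-1}\}\quad(1\le j\le d).
\]
Then $0\le H_j\le1$, and $Q_{3t}H_{j-1}\le H_j+C_2t$ on the states with distinct tags.
These states form an invariant set for $Q_{3t}$, so on this set
\[
Q_{3dt}H\le H_d+dC_2t\le(C_2/t)^d\,\bar Q^dH+dC_2t.
\]
Lemma \ref{Lem:collision} completes the proof, since $\alpha=d+d/4$.
\end{proof}

\appendix

\section{Standard estimates on SRW}\label{Sec:SRW}

Each label is a SRW jumping to each neighbor at rate $N^2/2$. Let $p_t$ be its transition kernel.
The coordinates are independent, and the usual one-dimensional bounds (see \cite[Chapter 2]{LL} and \cite[Appendix B]{TT}) give
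\begin{align}
p_t(x,z)&\le C(1+N^2t)^{-d/2}&&(0\le t\le1),\label{Eq:heat1}\\
\sum_z|p_t(x,z)-p_t(y,z)|&\le C(1+N^2t)^{-1/2}&&(t\ge0,\ x\sim y).\label{Eq:heat2}
\end{align}

\begin{lemma}\label{Lem:pair}
For $x\ne y$, $z\in\Z_N^d$ and $0\le t\le1$,
\[
\Pb\big(X_x(t)-X_y(t)=z\big)\le C(1+N^2t)^{-d/2}.
\]
\end{lemma}

\begin{proof}
We may assume $z\neq0$.
For a SSEP started from a deterministic set, the occupation variables of two distinct sites are negatively correlated \cite[Chapter VIII, Proposition 1.7]{Li}.
Apply this to the set $\{x,y\}$, and let $v:=p_t(x,\cdot)+p_t(y,\cdot)$.
The probability is at most $\sum_av(a)v(a-z)\le2\|v\|$, and we conclude by \eqref{Eq:heat1}.
\end{proof}

\section{Elementary facts on the reaction-diffusion equation}\label{Sec:PDE}

\begin{lemma}\label{Lem:PDE}
For any jump rate and any density $u$, the solution of \eqref{Eq:PDE} satisfies
\begin{equation}\label{Eq:PDEbasic}
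\varphi_t(\min u)\le u_t\le\varphi_t(\max u),\qquad \|\nabla u_t\|\le C\big(1+N^2\min\{t,1\}\big)^{-1/2}.
\end{equation}
Under \eqref{H} the following also hold.
\begin{itemize}
\item[(i)] We have $\|u_t-\rho_*\|\le Ce^{-\kappa t}$. The functions $J_t(\rho):=\exp\int_0^t(\kappa+R'(\varphi_v(\rho)))\,dv$ are bounded above and below by positive constants. Formula \eqref{Eq:A} is valid, and $J_t\to A'$ uniformly.
\item[(ii)] For every $T\ge1$ there is $\rho\in[-1,1]$ such that $\|u_T-\varphi_T(\rho)\|\le CT^{-1/2}e^{-\kappa T}$.
\end{itemize}
\end{lemma}

\begin{proof}
The system \eqref{Eq:PDE} is cooperative, its spatially constant solutions are given by $\varphi_t$, and $R(1)<0<R(-1)$. The comparison principle gives the first bound.
The second follows from \eqref{Eq:heat2} and
\[
u_t=p_{t'}u_{t-t'}+\int_0^{t'}p_sR(u_{t-s})\,ds,\qquad t':=\min\{t,1\}.
\]

Under \eqref{H}, $R(\rho)/(\rho-\rho_*)$ is at most a negative constant on $[-1,1]$, so $\varphi_t\to\rho_*$ uniformly and exponentially fast.
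Hence $J_t$ is bounded above and below, and converges uniformly.
Since $J_t=e^{\kappa t}\partial_\rho\varphi_t$, we have $e^{\kappa t}(\varphi_t(\rho)-\rho_*)=\int_{\rho_*}^\rho J_t$.
Together with \eqref{Eq:PDEbasic}, this gives the bound on $u_t$, the existence of $A$, and $J_t\to A'$.
Differentiating $A(\varphi_t(\rho))=e^{-\kappa t}A(\rho)$ at $t=0$ gives $A'R=-\kappa A$.
As $A(\rho_*)=0$ and $A'(\rho_*)=1$, we obtain \eqref{Eq:A}.

For (ii), the function $w_s:=e^{\kappa s}(u_s-\rho_*)$ is bounded by (i), and it solves the discrete heat equation with a source of size $O(e^{-\kappa s})$.
So $w_T=p_{T/2}w_{T/2}+O(e^{-\kappa T/2})$.
Summing \eqref{Eq:heat2} along a path of length at most $dN$, we get $\max w_T-\min w_T\le CT^{-1/2}$.
By \eqref{Eq:PDEbasic} we can choose $\rho\in[-1,1]$ with $\varphi_T(\rho)=u_T(0)$.
\end{proof}

\end{document}
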